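\documentclass[12pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\gr}{gr}

\title[Integrability for every rational $b$]{Integrability of $b$-deformed maps and Hurwitz numbers for every rational $b$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Maps and branched coverings can be counted with a weight $b$ that measures non-orientability. Their generating functions solve classical integrable hierarchies for $b=0$, $b=1$ and the dual value $b=-\frac12$. We prove Hirota bilinear equations for every rational $b>-1$. They hold for $b$-Hurwitz series with an arbitrary content weight, and for maps and bipartite maps with arbitrary face weights. In other words, they hold for discrete and continuous $\beta$-ensembles at every rational $\beta>0$.

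The equations also couple each rational $b$ to $b=0$. We deduce algebraic differential equations, hence recurrences valid in all genera, for constellations with any number of colours, for rationally weighted Hurwitz numbers, and for maps with face degrees in any eventually periodic set. The proof rests on a switching argument for pairs of paths with steps $r$ and $s$, where $1+b=s/r$.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper asks for which weights on non-orientability the enumeration of maps is an integrable problem. A \emph{map} is a connected multigraph drawn on a closed surface, orientable or not, so that its faces are discs.

On orientable surfaces, the generating function of maps solves the KP hierarchy. Goulden and Jackson~\cite{GJ08} turned this fact into a recurrence for triangulations by size and genus. Recurrences followed for maps~\cite{CC15}, bipartite maps~\cite{KZ15}, constellations~\cite{Lou19} and, recently, bipartite maps with bounded face degrees~\cite{Bon26}. Bonzom, Chapuy and Do\l\k{e}ga~\cite{BCD22} dealt with all surfaces at once. Starting from the BKP hierarchy~\cite{VdL01}, they found polynomial differential equations for triangulations, maps and bipartite maps.

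These two theories are the cases $b=0$ and $b=1$ of a one-parameter family~\cite{GJ96,LaC09,CD22}. A rooted map $M$ receives the weight $b^{\eta(M)}$, where the nonnegative integer $\eta(M)$ vanishes exactly when $M$ is orientable. Schur functions become Jack polynomials, and matrix integrals become $\beta$-ensembles with $\beta=2/(1+b)$. The Virasoro constraints survive for all $b$. The hierarchies come from determinants and Pfaffians, and to our knowledge they have been available only for $\beta=1,2,4$ \cite{AvM01,VdL01,BS09,BCD23}. We show that there is a hierarchy for each rational $b>-1$.

Throughout, $r$ and $s$ are coprime positive integers, and
\[
1+b=s/r,\qquad \theta=r/s,\qquad \eps=s-r .
\]

\subsection*{Hurwitz numbers}
The box in row $i$ and column $j$ of a partition $\la$ has \emph{content} $c=s(j-1)-r(i-1)$. Products over $c\in\la$ run over the boxes. For a function $G$, put
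\[
Z(G)=\sum_\la\frac{t^{|\la|}}{H_\la}\prod_{c\in\la}G(c),\qquad
H_\la=\prod_{\square\in\la}(s\,\mathrm{arm}+r\,\mathrm{leg}+s)(s\,\mathrm{arm}+r\,\mathrm{leg}+r).
\]
This is the series of $G$-weighted $b$-Hurwitz numbers. If $G(c)=r^2\prod_{i=1}^m(u_i+c/r)$, then $(1+b)\,t\partial_t\log Z$ is the $b$-weighted series of rooted constellations, or generalized coverings with $m$ branch points~\cite{CD22}. Here $t$ marks the degree and $u_i$ marks the preimages of the $i$-th point, which determines the genus. The case $m=3$ gives bipartite maps. If $G(-rN)=0$, then $Z(G)$ is the partition function of a discrete $\beta$-ensemble with $N$ particles~\cite{BGG17}.

Our equations involve two wave functions. Let
\[
Y_\la(x)=x\prod_{c\in\la}\frac{(x-c-s)(x-c+r)}{(x-c)(x-c-\eps)} .
\]
Write $(m^n)$ for the rectangle with $n$ rows of length $m$, and set
\begin{multline}\label{eq:psi}
\psi_{m,n}(G;x)=\sum_{\la}\sum_{\nu\subset(m^n)}\frac{t^{|\la|+|\nu|}}{H_\la H_\nu}
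\prod_{c\in\la}G(c)\frac{(x-c-nr)(x-c+ms)}{(x-c)(x-c-\eps)}\\
\times\prod_{c\in\nu}\frac{(c+nr)(c-ms)\,G(x+c)}{Y_\la(x+c)\,Y_\la(x+c+\eps)} .
\end{multline}
The wave functions are
\[
\phi_-(x)=A_-(x)\,\psi_{2r-1,s-1}(G;x),\qquad
\phi_+(x)=A_+(x)\,\psi_{r-1,2s-1}\bigl(G(\cdot-rs);x+2rs\bigr),
\]
where $A_\pm$ are rational functions depending only on $r$ and $s$, given in~\eqref{eq:A}. Finally, define integers $\Delta_j$ and a function $\omega$ on $\Z$ by $\omega(-rs)=1$ and
\[
\Delta(q)=\sum_j\Delta_jq^j=\frac{(1-q)(1-q^{rs})}{(1-q^r)(1-q^s)},\qquad
\frac{\omega(x+1)}{\omega(x)}=t\prod_jG(x+r+j)^{\Delta_j}.
\]
Statements about formal series are always meant coefficient by coefficient. We write $(x)_k=\Gamma(x+1)/\Gamma(x-k+1)$, and $[x^{-j}]$ extracts a coefficient at $x=\infty$.

\begin{theorem}[Bilinear identity for $b$-Hurwitz numbers]\label{thm:main}
Let $G$ be holomorphic and nonzero near each integer.
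\begin{enumerate}
\item[(i)] The functions $\phi_-(x)/\Gamma(-x)$ and $\phi_+(x)/\Gamma(x+1)$ are holomorphic near the integers, and
\begin{equation}\label{eq:RH}
\frac{\phi_-(x)}{\Gamma(-x)}=(-1)^x\,\omega(x)\,\frac{\phi_+(x)}{\Gamma(x+1)}\qquad(x\in\Z).
\end{equation}
\item[(ii)] Let tildes refer to a second triple $(\tilde r,\tilde s,\tilde G)$, and let $k\in\Z$. Let $f,\tilde f$ be holomorphic near the integers, with $f(x)\omega(x)=\tilde f(x)\tilde\omega(x-k)$ on $\Z$. Then
\begin{equation}\label{eq:wr}
f(x)\,(x)_k\,\phi_-(x)\,\tilde\phi_+(x-k)-\tilde f(x)\,(x)_k^{-1}\,\phi_+(x)\,\tilde\phi_-(x-k)
\end{equation}
has no pole at any integer.
\end{enumerate}
\end{theorem}

To read off a hierarchy, take $G(c)=\exp(\sum_{i\ge0}t_ic^i)$ with formal times $t_i$, and likewise for $\tilde G$. Then $\omega(x)=t^xE(x)$, where the coefficients of $E$ are polynomials in $x$. With $f=t^{-k}\tilde E(x-k)$ and $\tilde f=E$, the function~\eqref{eq:wr} is a polynomial. So for all $j\geq1$,
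\begin{equation}\label{eq:hirota}
[x^{-j}]\;t^{-k}\tilde E(x-k)(x)_k\,\phi_-(x)\tilde\phi_+(x-k)
=[x^{-j}]\;E(x)(x)_k^{-1}\phi_+(x)\tilde\phi_-(x-k).
\end{equation}
Since $\partial/\partial t_i$ inserts $\sum_{c\in\la}c^i$, the coefficients of $\phi_\pm$ at infinity are differential operators applied to $Z(G)$ and $Z(G(\cdot-rs))$. Thus~\eqref{eq:hirota} with $(\tilde r,\tilde s)=(r,s)$ is a closed system of Hirota equations for $Z$.

For $r=s=1$ this is the Toda chain. For example, take $k=1$, $\tilde G=G(\cdot+1)$, $f=1$ and $\tilde f=tG(0)$. The coefficient of $x^{-2}$ in~\eqref{eq:wr} is then the Toda equation of~\cite{Oko00,OS01},
\[
Z(G)^2\,(t\partial_t)^2\log Z(G)=t\,G(0)\,Z(G(\cdot+1))\,Z(G(\cdot-1)).
\]

\subsection*{Maps}
Let $w_0(x)=e^{-\theta x^2/2}$ on $\mathbb R$ for maps, and $w_0(x)=x^\gamma e^{-\theta x}$ on $\mathbb R_+$ for bipartite maps. Put $A_0=1$ and $A_0=x$, respectively. With a formal potential $V=\sum_{k\ge1}t_kx^k$ and $w=w_0e^V$, define
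\[
\av{f}_N=\frac1{c_N}\int f\prod_{i<j}|x_i-x_j|^{2\theta}\prod_{i=1}^Nw(x_i)\,dx_i,\qquad \tau=\av1_N ,
\]
where $c_N$ is chosen so that $\tau=1$ at $V=0$. The coefficients of $\tau$ are polynomials in $N$ and $\gamma$. Substitute
\begin{equation}\label{eq:subs}
t_k=\theta p_kt^k/k,\qquad N=u,\qquad\gamma=\theta(v-u+1)-1 .
\end{equation}
Then $(1+b)\,t\partial_t\log\tau$ counts rooted maps or bipartite maps with weight $b^{\eta(M)}$; see \cite{LaC09,CD22} and \cite[Appendix]{BCD23}. For maps, $u$ marks vertices and $p_k$ marks faces of degree $k$. For bipartite maps, $u,v$ mark the two colours and $p_k$ marks faces of degree $2k$.

Let $J_\la$ be the Jack polynomial of parameter $1+b$, viewed as a polynomial in the power sums. Put $\la_+=((r-1)^{2s-1})$, $\la_-=((2r-1)^{s-1})$, and
\[
\Psi_\pm(x)=J_{\la_\pm}(\xi_1,\xi_2,\dots)\prod_i(x-x_i)^{\pm r},\qquad
\xi_k=\frac{\partial_x^{k-1}}{(k-1)!}\Bigl(\frac{w'(x)}{\theta w(x)}+\sum_i\frac2{x-x_i}\Bigr).
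\]
We expand $\Psi_\pm$ at $x=\infty$.

\begin{theorem}[Bilinear identity for $b$-weighted maps]\label{thm:maps}
Let $\ell=3rs$ and $N\ge3s$, and in the bipartite case let $\gamma\ge r+1$. Then $A_0^\ell\av{\Psi_+}_N$ is a polynomial in $x$. There is a constant $\kappa_N\ne0$, independent of $V$, such that
\begin{equation}\label{eq:cauchy}
[x^{-1}]\,f\,\av{\Psi_-}_{N+s}=\kappa_N\int f\,\av{\Psi_+}_N\,w^s\,dx\qquad\text{for all }f\in A_0^\ell\,\C[x].
\end{equation}
Consequently, for two potentials $V,\tilde V$, for $M\geq 3s$ and for $f\in A_0^{2\ell}\,\C[x]$,
\begin{equation}\label{eq:hirotamaps}
[x^{-1}]\,f\Bigl(\kappa_Ne^{sV}\av{\Psi_+}^V_N\av{\Psi_-}^{\tilde V}_{M+s}
-\kappa_Me^{s\tilde V}\av{\Psi_-}^V_{N+s}\av{\Psi_+}^{\tilde V}_M\Bigr)=0 .
\end{equation}
\end{theorem}

The coefficients of $\av{\Psi_\pm}$ are differential operators in the face variables applied to $\tau$. So~\eqref{eq:hirotamaps} plays, for each rational $b$, the role that KP plays for $b=0$ and BKP for $b=1$. These hierarchies are strong enough to close the counting problem.

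\begin{theorem}[Differential equations for every rational $b$]\label{thm:ode}
Let $b>-1$ be rational, and let $\mathcal Z(t)$ be one of the following series, whose parameters may be indeterminates:
\begin{enumerate}
\item[(a)] $Z(G)$, where $G$ is a rational function without integer zeros or poles;
\item[(b)] the series $\tau$ of maps or of bipartite maps, where $\sum_kp_kx^k$ is a rational function.
\end{enumerate}
Then $\mathcal Z$ satisfies a nonzero linear differential equation in $t$ whose coefficients are rational functions of $t$ and of correlators of the orientable model. Its order is bounded in terms of $r$, $s$ and the degree of the rational function. Moreover, $\mathcal Z$ and $t\partial_t\log\mathcal Z$ satisfy algebraic differential equations with polynomial coefficients.
\end{theorem}

The orientable correlators are specified in Section~\ref{sec:ode}. By a theorem of Hurwitz~\cite{Hur89}, extracting coefficients in a minimal algebraic differential equation gives a recurrence, with polynomial coefficients and convolution sums, that determines the series from finitely many terms. We thus get such recurrences for constellations with any number of colours, for $D$-angulations, and for maps with face degrees in any eventually periodic set. The existence of the equations of~\cite{BCD22} corresponds to $b=1$ with $p_k=z$ or $p_k=\delta_{k,3}$.

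We prove nothing for irrational $b$. With four or more branch points, we control the numbers of preimages but not a full ramification profile. The orders of our equations are probably far from minimal.

\subsection*{Related work}
Some structure beyond $\beta=1,2,4$ was known for special weights. For even $\beta$, Rumanov~\cite{Rum15} found Lax pairs at the soft edge. At $\beta=6$, Grava, Its, Kapaev and Mezzadri~\cite{GIKM16} showed that his pair is gauge equivalent to the one for $\beta=2$. Rahman and Forrester~\cite{RF21} obtained one-face recurrences at $\beta=6$ and $\frac23$. Blow-up equations~\cite{NY05,BSh15} are bilinear and hold for generic parameters, but they mix several values of $\beta$ and involve infinite sums over shifted parameters.

Several of our ingredients come from elsewhere. The sum~\eqref{eq:psi} is a rank two Nekrasov function, close to the $qq$-characters of~\cite{Nek16}. Rectangular Jack polynomials are Virasoro singular vectors~\cite{MY95}, and the shapes $\la_\pm$ were suggested by the $SL_2$ symmetry of the logarithmic extensions of minimal models~\cite{FGST06,TW15}. Our proofs use no conformal field theory. For $\beta=1,4$, formula~\eqref{eq:cauchy} reflects the known link between skew-orthogonal and orthogonal polynomials~\cite{AFNvM00}. The switching is modelled on the one in~\cite{GV85}.

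\subsection*{Structure of the paper}
Section~\ref{sec:jack} collects facts on Jack polynomials. Sections~\ref{sec:paths}, \ref{sec:maps} and~\ref{sec:ode} prove Theorems~\ref{thm:main}, \ref{thm:maps} and~\ref{thm:ode}, respectively. The appendix writes out one equation for $b=2$.

\section{A few words on Jack polynomials}\label{sec:jack}

The coefficient of $p_1^{|\la|}$ in $J_\la$ is $1$. We also use the following two formulas~\cite[VI.10]{Mac95}:
\begin{equation}\label{eq:jack}
J_\la(X,X,\dots)=\prod_{c\in\la}\Bigl(X+\frac cr\Bigr),\qquad
\exp\Bigl(\theta\sum_k\frac{p_k\tilde p_k}k\Bigr)=\sum_\la\frac{r^{2|\la|}}{H_\la}J_\la(p)J_\la(\tilde p).
\end{equation}
Write $J_\nu[z]$ for the evaluation in variables $z_1,\dots,z_n$. The binomial formula~\cite{OO97} states that
\[
\frac{J_\nu[1+z]}{J_\nu[1^n]}=\sum_\mu\binom\nu\mu\frac{J_\mu[z]}{J_\mu[1^n]},
\]
where $\binom\nu\mu$ is a symmetric polynomial in the $\nu_i-\theta i$ whose top homogeneous part is a nonzero multiple of $J_\mu[\nu]$.

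\begin{lemma}\label{lem:rect}
Let $\mathcal E(F)=\sum_{\nu\subset(m^n)}F(\nu)H_\nu^{-1}\prod_{c\in\nu}(c+nr)(c-ms)$. Then $\mathcal E(q^{|\nu|})=(1-q)^{mn}$. If $F$ is a symmetric polynomial in the $\nu_i-\theta i$ of degree at most $mn$, then $\mathcal E(F)$ is a fixed nonzero multiple of the coefficient of $J_{(m^n)}$ in its part of degree $mn$.
\end{lemma}

\begin{proof}
Taking $\tilde p_k=-m/\theta$ in~\eqref{eq:jack} gives $\mathcal E\bigl(J_\nu[z]/J_\nu[1^n]\bigr)=\prod_i(1-z_i)^m$. Setting $z_i=q$ proves the first claim. Now replace $z$ by $1+z$. The right side becomes a nonzero multiple of $J_{(m^n)}[z]$, so $\mathcal E\bigl(\binom\nu\mu\bigr)\ne0$ exactly when $\mu=(m^n)$.
\end{proof}

View $\pi_k(\la)=ks\sum_{c\in\la}c^{k-1}$, for $k\geq1$, as a variable of degree $k$. For a polynomial $f$ in the $\pi_k$, let
\[
\av f_G=\sum_\la f(\la)\frac{t^{|\la|}}{H_\la}\prod_{c\in\la}G(c),
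\]
and let $f^x$ be obtained from $f$ by $\pi_k\mapsto\pi_k+ksx^{k-1}$. Suppose that $G=G_1/G_2$ is a quotient of polynomials. Nekrasov's equation~\cite{Nek16,BGG17} states that
\begin{equation}\label{eq:nek}
\bigl\langle G_2(x)\,Y_\la(x+\eps)\,f+t\,G_1(x)\,Y_\la(x)^{-1}f^x\bigr\rangle_G\quad\text{is a polynomial in }x.
\end{equation}
The residues cancel in pairs: if $\la^+$ is $\la$ plus a box of content $c$, then $H_{\la^+}/H_\la=-Y_\la'(c)\operatorname{Res}_{c+\eps}Y_{\la^+}$; see~\cite{Ker00}.

\section{The case of Hurwitz numbers}\label{sec:paths}

\subsection{Partitions as paths}
A \emph{path} is a sequence of black steps $v\to v+r$ and white steps $v\to v+s$. We name each step by its starting point, using $B$ for black steps and $W$ for white ones.

A path from $a$ to $e$ with $m$ white and $n$ black steps encodes a partition $\nu\subset(m^n)$. Its boxes are the pairs $(W,B)$ with $W$ before $B$, and such a box contributes $(B-W)(B-W-\eps)$ to $H_\nu$. The empty partition takes all its black steps first and turns at the \emph{corner} $o=a+nr$.

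Adding a box of content $c$ exchanges a black and a white step that meet at $y=o+c$. The black step moves from $y-r$ to $y+\eps$, and the white step moves from $y$ to $y-r$. By induction on $|\nu|$,
\begin{equation}\label{eq:Y}
Y_\nu(x-o)=(x-a)\prod_B\frac{x-B-r}{x-B}=(x-e)\prod_W\frac{x-W}{x-W-s}.
\end{equation}

Consider two paths, from $a_1$ to $e_1$ and from $a_2$ to $e_2$, with $a_1-a_2\notin\Z$. Given a function $\mathsf w$, we assign to the pair the weight
\begin{equation}\label{eq:Omega}
\Omega=\frac{\prod_B\mathsf w(B)}{\prod_{B,W}(B-W)\ \prod_v(e_1-v)(e_2-v)} .
\end{equation}
Here $B$, $W$ and $v$ run over the black steps, the white steps and all the steps of \emph{both} paths.

\begin{lemma}\label{lem:box}
Let the two paths encode $\nu$ and $\mu$, the second with corner $o_2$. Adding a box to $\nu$ at the vertex $y$, with result $\nu^+$, multiplies $\Omega$ by
\[
\frac{\mathsf w(y+\eps)}{\mathsf w(y-r)}\cdot\frac{H_\nu}{H_{\nu^+}}\cdot
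\frac{(y-a_1)(y-e_1)(y-a_2)(y-e_2)}{Y_\mu(y-o_2)\,Y_\mu(y+\eps-o_2)} .
\]
\end{lemma}

\begin{proof}
The product over $v$ contributes $\prod_i(y-e_i)/(y+\eps-e_i)$. By~\eqref{eq:Y}, the pairs $(B,W)$ with one step in each path contribute
\[
\frac{(y-a_2)(y+\eps-e_2)}{Y_\mu(y-o_2)\,Y_\mu(y+\eps-o_2)} .
\]
It remains to follow $H_\nu/\prod(B-W)$, with the product restricted to the first path. The exchanged pair multiplies this quotient by $-r^2$. Each earlier step $v\to v'$ multiplies it by $(y-v)/(y-v')$, and each later step by $(v'-y-\eps)/(v-y-\eps)$, whatever its colour. These two products telescope to $(y-a_1)/r$ and $(e_1-y-\eps)/r$. The total is $(y-a_1)(y+\eps-e_1)$, which gives the lemma.
\end{proof}

\subsection{Switching}
Let $K$ be a large multiple of $rs$. The first path goes from $-K$ to $K$. The second goes from $x-(s-1)r$ to $x+(2r-1)s$, so its length is $3rs-r-s$. If it has $m$ white and $n$ black steps, then $(m+1)s+(n+1)r=3rs$. Since $r$ and $s$ are coprime, there are exactly two solutions.

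We require the two paths to have $K/r+s-1$ black steps in total. This leaves two types of pairs:
\[
\begin{array}{llll}
\text{type }-:&(m,n)=(2r-1,s-1),&o_1=0,&o_2=x;\\
\text{type }+:&(m,n)=(r-1,2s-1),&o_1=-rs,&o_2=x+rs.
\end{array}
\]
Let $\Phi_\pm(x)$ be the sum of $\Omega$ over the pairs of type $\pm$.

\begin{lemma}\label{lem:switch}
Let $x=x_0+\delta$ with $x_0\in\Z$ and $|x_0|+2rs<K$. Let $\mathsf w$ be holomorphic near the integers of $[-K,K-r]$. As $\delta\to0$,
\[
\Phi_\pm=O(\delta^{-2})\qquad\text{and}\qquad\Phi_-+\Phi_+=O(\delta^{-1}).
\]
\end{lemma}

\begin{proof}
Superpose the two paths at $\delta=0$. If they have no common vertex, then $\Omega$ is regular. Between two consecutive common vertices, the paths either share a single step or leave with different colours. In the second case, call the two portions a \emph{bubble}. To \emph{switch} a bubble is to exchange its portions between the paths. Bubbles can be switched independently, and we group the pairs into classes under switching.

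Fix a class. Let $\sigma_i=1$ if the second path enters the $i$-th bubble with a black step, and $\sigma_i=-1$ otherwise. The factors of the denominator of~\eqref{eq:Omega} that vanish at $\delta=0$ are the following.
\begin{itemize}
\item Each bubble gives one factor $B-W=\sigma_i\delta$, from its two first steps.
\item The last common vertex gives one factor $\pm\delta$, which is the same throughout the class. It is $e_2-v$ if the second path ends there, and $B-W$ otherwise.
\end{itemize}
In the $i$-th bubble, translate the portion that starts in black by $(\delta+\delta_i)/2$ from its integer position, and the other portion by $(\delta-\delta_i)/2$. Formula~\eqref{eq:Omega} does not record to which path a step belongs. So its remaining factors form a single function $F(\delta,\delta_1,\delta_2,\dots)$, holomorphic near $0$, and for every member of the class
\[
\Omega=\pm\,\frac{F(\delta,\sigma_1\delta,\sigma_2\delta,\dots)}{\delta\,\prod_i(\sigma_i\delta)} .
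\]
Summing over one $\sigma_i$ replaces $F/(\sigma_i\delta)$ by $(F|_{\delta_i=\delta}-F|_{\delta_i=-\delta})/\delta$, which is holomorphic. Hence the whole class contributes $O(\delta^{-1})$. This proves the second estimate.

Call a bubble \emph{unbalanced} if its portions have different numbers of black steps. Two unbalanced bubbles would produce three different values of $n$, so there is at most one. Fixing the type therefore fixes at most one $\sigma_i$, and the sum over the others is $O(\delta^{-2})$.
\end{proof}

\subsection{Removing the cutoff}
Define
\[
\Gamma_{m,n}(x)=\frac{r^{(m+1)x/r}\,s^{-(n+1)x/s}}{\prod_{j=1}^m(x+js)}
\prod_{j=0}^m\Gamma\Bigl(1+\frac{x+js}r\Bigr)\prod_{j=0}^n\Gamma\Bigl(\frac{jr-x}s\Bigr),
\]
and put $\Gamma_-(x)=\Gamma_{2r-1,s-1}(x)$ and $\Gamma_+(x)=\Gamma_{r-1,2s-1}(x+2rs)$. Both have a double pole at $x=-rs$. By the Gauss multiplication formula,
\begin{equation}\label{eq:A}
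A_-(x)\propto\frac{\Gamma_-(x)}{\Gamma(x+1)^2\,\Gamma(-x)}\qquad\text{and}\qquad
A_+(x)\propto\frac{\Gamma_+(x)}{\Gamma(x+1)\,\Gamma(-x)^2}
\end{equation}
are rational functions whose zeros and poles are integers. We take $A_-$ monic, and scale $A_+$ so that~\eqref{eq:RH} holds at $x=-rs$, $t=0$. For $r=s=1$ this gives $A_-=1$ and $A_+=-1/(x+1)$. In general, with $g=\Delta'(1)=(r-1)(s-1)/2$, counting factors gives
\begin{equation}\label{eq:deg}
\deg A_-=3g+rs-1,\qquad\deg A_+=3g-rs .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Treat $t$ as a nonzero complex number for the moment. Choose $\mathsf w_*$, holomorphic and nonzero near the integers, with $\mathsf w_*(y+\eps)=tG(y)\,\mathsf w_*(y-r)$. By the definition of $\Delta$,
\begin{equation}\label{eq:omega}
\omega(x)=\prod_{j=0}^{s-1}\frac{\mathsf w_*(x+jr)}{\mathsf w_*(-rs+jr)}\qquad(x\in\Z).
\end{equation}
Next choose $\mathsf w$ with $\mathsf w(y+\eps)=tG(y)\,\mathsf w(y-r)/(y^2-K^2)$. We can arrange that $\mathsf w(y)\sim e^{i\pi y/s}K^{-2y/s}\mathsf w_*(y)$ as $K\to\infty$ with $y$ bounded.

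Apply Lemma~\ref{lem:box} to the boxes of the first path and then to those of the second. This gives $\Phi_\pm=\Omega_\pm\psi^K_\pm$. Here $\Omega_\pm$ is the weight of the pair of empty partitions, and $\psi_\pm^K$ is the sum defining $\phi_\pm/A_\pm$, with $\la$ confined to a rectangle whose sides grow with $K$.

Put $X=o_2-o_1$. Up to sign, the factors of the denominator of $\Omega_\pm$ that depend on $x$ are
\begin{gather*}
X+js+ir\quad(0\le j\le m,\ i\ge1),\qquad X-jr-is\quad(0\le j\le n,\ i\ge0),\\
X+js\quad(1\le j\le m),
\end{gather*}
together with $m+n$ factors $K-v\sim K$. The index $i$ stops at $K/r+O(1)$ in the first family and at $K/s+O(1)$ in the second. The product formula for the Gamma function gives
\[
\Omega_\pm\sim C_K^\pm\,K^{\pm x}\,\Gamma_\pm(x)\prod_B\mathsf w(B),
\]
where $C^\pm_K$ does not depend on $x$, $t$ or $G$. The ratio of the two sides is holomorphic and tends to $1$ on bounded sets.

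By~\eqref{eq:omega}, at an integer $x$ the product $\prod_B\mathsf w(B)$ for type $+$, divided by the one for type $-$, is asymptotic to $(-K^{-2})^{x+rs}\omega(x)$. Lemma~\ref{lem:switch} now shows that $\Gamma_\pm\psi_\pm^K$ have at most double poles at $x$, and that
\[
[\delta^{-2}]\,(\Gamma_-\psi_-^K)(x+\delta)=C_K\,(1+o(1))\,(-1)^x\omega(x)\,[\delta^{-2}]\,(\Gamma_+\psi_+^K)(x+\delta).
\]
Here $C_K$ is a constant and the term $o(1)$ does not depend on $t$, so this is an identity of Laurent polynomials in $t$. Its constant term at $x=-rs$ shows that $C_K$ has a nonzero limit. Let $K\to\infty$ in each coefficient. Since $\Gamma(-x)\Gamma(x+1)=-\pi/\sin\pi x$, we obtain (i).

For (ii), write $\hat\phi_\pm$ for the two holomorphic functions in (i). Then~\eqref{eq:wr} equals
\[
-\frac\pi{\sin\pi x}\Bigl(f(x)\,\hat\phi_-(x)\,\hat{\tilde\phi}_+(x-k)-(-1)^k\tilde f(x)\,\hat\phi_+(x)\,\hat{\tilde\phi}_-(x-k)\Bigr),
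\]
and the bracket vanishes on $\Z$ by~\eqref{eq:RH}.
\end{proof}

\begin{remark}\label{rem:formal}
Fix an integer $x$ and an order in $t$, and clear the denominator of $\omega(x)$. Part (i) then consists of polynomial identities in finitely many derivatives of $G$. So it remains true when $G$ has integer zeros or depends on formal parameters.
\end{remark}

\begin{remark}
Take $(r,s)=(2,3)$ and $x=-5$, so that $\omega(x)=tG(-4)G(-2)/G(-3)$. At order $t^4$, equation~\eqref{eq:RH} matches the column $\la=(1^4)$ in $\phi_-$ with the row $\la=(3)$ in $\phi_+$. Both sides are multiples of $G(0)G(-2)G(-4)G(-6)$, and the equality of the constants can be checked by hand.
\end{remark}

\section{The case of maps}\label{sec:maps}

We obtain Theorem~\ref{thm:maps} as a scaling limit of Theorem~\ref{thm:main}. In this section $t$ is the variable of $Z(G)$, and the substitution~\eqref{eq:subs} is not made. We work at a fixed order in the times $t_k$, and begin with bipartite maps.

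\subsection{An exact identity}
Let $N_+=N$, $N_-=N+s$, $S=rN_-$ and $S'=S+rs$. For a small $h>0$, take
\[
G(c)=(c+S)(c+S+\eps+s\gamma)\,e^{shV'(hc)} .
\]
Only partitions $\la$ with at most $N_\pm$ rows contribute to $\phi_\pm$. By~\eqref{eq:omega}, $\omega(x)$ is finite and nonzero for $x\ge-S$. For $x\le-S'$, its inverse is a power of $t$ times a product of values of $G$ that includes $G(-S)=0$. So by~\eqref{eq:RH} and Remark~\ref{rem:formal}, $\phi_+$ has no pole at $x\le-S'$.

Put $\Pi=(x+1)\cdots(x+S')$. Then $P=\Pi\phi_+$ is a polynomial, and its degree is bounded uniformly in the order in $t$. The function $C=\phi_-/\Pi$ has at most simple poles, at the integers $x\ge-S'$, and~\eqref{eq:RH} gives their residues. Hence, for every polynomial $f$ vanishing at the $rs$ integers of $[-S',-S)$,
\begin{equation}\label{eq:disc}
[x^{-1}]\,fC=-\sum_{x\ge-S}\frac{\omega(x)}{(x+S')!^2}\,f(x)P(x).
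\end{equation}

\subsection{The limit}
Put $l_i=\la_i+\theta(N_\pm-i)$. At $V=0$, the weight of $\la$ in $Z(G)$ or $Z(G(\cdot-rs))$ is proportional to
\[
\prod_{i<j}\frac{\Gamma(l_i-l_j+1)\,\Gamma(l_i-l_j+\theta)}{\Gamma(l_i-l_j)\,\Gamma(l_i-l_j+1-\theta)}\ \prod_it^{l_i}\frac{\Gamma(l_i+\gamma+1)}{\Gamma(l_i+1)} .
\]
This is the usual Meixner form of the hook product~\cite{BO05}. In particular, the series in $t$ in~\eqref{eq:disc} converge for $0<t<1$. Set
\[
t=e^{-rh},\qquad x=y/h,\qquad x_i=shl_i,
\]
and let $h\to0$. By Stirling's formula and dominated convergence, normalized sums of polynomials in $h$ and the $x_i$ converge to the integrals $\av\cdot_{N_\pm}$.

Expand the other factors of~\eqref{eq:psi} at $y=\infty$. We have $(m+1)s-(n+1)r=\mp rs$ for type $\pm$. So the rational factors attached to the boxes of $\la$ have the limit $\prod_i(1-x_i/y)^{\pm r}$.

By~\eqref{eq:Y}, the factor $tG/(Y_\la Y_\la)$ attached to a box $c\in\nu$ is
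\[
\exp\Bigl(\sum_{k\ge1}h^kc^{k-1}\bigl(r\xi_k(y)+O(h)\bigr)\Bigr).
\]
The sum $\sum_{c\in\nu}c^{k-1}$ is a symmetric polynomial in the $\nu_i-\theta i$, with top part $s^{k-1}\sum_i\nu_i^k/k$. So in the product over $\nu$, the coefficient of $h^j$ has degree at most $j$. Its part of degree $j$ is that of $s^j\exp(\theta\sum_{k,i}\xi_k\nu_i^k/k)$. By Lemma~\ref{lem:rect} and~\eqref{eq:jack}, the sum over $\nu$ is a nonzero constant times $h^{|\la_\pm|}(J_{\la_\pm}(\xi)+O(h))$.

Now use~\eqref{eq:deg}. After division by scalars that do not depend on $V$,
\[
P\longrightarrow y^{3g+rs}\av{\Psi_+(y)}_N,\qquad C\longrightarrow y^{3g-1}\av{\Psi_-(y)}_{N+s}.
\]
Since $3g+rs\le\ell$, the first limit proves the polynomiality claim.

At $V=0$, the ratio of consecutive values of $\omega(x)/(x+S')!^2$ is
\[
t\Bigl(1+\frac{2(S+r+g)+\eps+s\gamma-2(S'+1)}x+O(x^{-2})\Bigr)
=t\Bigl(1+\frac{s\gamma-rs-1}x+O(x^{-2})\Bigr).
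\]
The potential contributes a further factor tending to $e^{sV(y)}$. So the right side of~\eqref{eq:disc} is, up to a scalar, a Riemann sum against $y^{-rs-1}w(y)^s\,dy$. Dominated convergence applies, since $s\gamma-rs-1\ge0$. Every polynomial divisible by $y^{rs}$ is a limit of admissible test functions.

Thus the two sides of~\eqref{eq:cauchy}, without $\kappa_N$, are limits of proportional functionals, and the factor of proportionality does not depend on $f$ or $V$. Neither limit is zero at $V=0$. Indeed, the term $\xi_1^{|\la_\pm|}$ of $J_{\la_\pm}$ gives $\av{\Psi_\pm}$ a nonzero leading coefficient. Hence $A_0^\ell\av{\Psi_+}_N$ is a nonzero polynomial, while $A_0^\ell\av{\Psi_-}_{N+s}$ is nonzero and has negative degree because $N\ge3s$. The factor therefore tends to a nonzero limit $\kappa_N$. This proves~\eqref{eq:cauchy} for bipartite maps.

For maps, substitute $x\mapsto\gamma/\theta+x\sqrt{\gamma/\theta}$. An affine change of variable multiplies $\Psi_\pm$ and the residue at infinity by constants. Up to constant factors, $w_0\to e^{-\theta x^2/2}$ and $A_0\to1$ as $\gamma\to\infty$, and all moments converge. The argument of the previous paragraph applies again.

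Finally, by~\eqref{eq:cauchy}, both terms of~\eqref{eq:hirotamaps} equal
\[
\kappa_N\kappa_M\int f\,\av{\Psi_+}^V_N\,\av{\Psi_+}^{\tilde V}_M\,w_0^s\,e^{sV+s\tilde V}dx .
\]
This completes the proof of Theorem~\ref{thm:maps}.\qed

\section{Differential equations}\label{sec:ode}

Let $\F$ be the field generated by the parameters, which we may embed in $\C$. Polynomials in $\pi_1,\pi_2,\dots$ are graded by $\deg\pi_k=k$. For a space $\N$ of such polynomials, $\gr\N$ denotes the span of the top homogeneous parts of its elements.

\subsection{Two finiteness lemmas}

\begin{lemma}\label{lem:rank}
Let $\K$ be a field of characteristic $0$, and let $\N\subset\K[\pi_1,\pi_2,\dots]$ be a linear subspace. Let $d,e\ge0$, $R\ge1$ and $\rho\ne0$ be integers. Suppose that $\gr\N$ contains
\begin{enumerate}
\item[(L)] the ideal generated by the $\pi_k$ with $k>d$;
\item[(B)] for each $k\ge R$, the coefficient of $z^k$ times any Laurent monomial in $y_1,\dots,y_d$ in
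\[
\prod_{a=1}^d(1-y_az)^e\,\exp\Bigl(\sum_j\frac{\pi_j}j\Bigl(\rho z^j+\sum_{a=1}^dy_a^{-j}\Bigr)\Bigr).
\]
\end{enumerate}
Then $\N$ has codimension at most $\binom{R+d-1}d$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a linear form, supported in one degree, that vanishes on $\gr\N$. By (L), $F(q)=\varphi(\exp\sum_j\pi_jq_j/j)$ is a polynomial in $q_1,\dots,q_d$ only. By (B), substituting $q_j=\rho z^j+\sum_ay_a^{-j}$ gives a polynomial of degree less than $R$ in $z$. The first $d$ power sums of $d$ variables are algebraically independent, so the same holds for $F(q_1+\rho z,\dots,q_d+\rho z^d)$.

Write $\sum_kQ_kz^k=\exp(\rho\sum_{j\le d}\pi_jz^j/j)$. We have shown that $\varphi$ kills every multiple of $Q_k$ for $k\ge R$. Hence $\gr\N$ contains these multiples.

We have $kQ_k=\rho\sum_{j\le d}\pi_jQ_{k-j}$. So at a common zero of $Q_R,\dots,Q_{R+d-1}$, the exponential is a polynomial in $z$, which forces $\pi_1=\dots=\pi_d=0$. These $d$ polynomials therefore form a regular sequence in $\K[\pi_1,\dots,\pi_d]$. The quotient has dimension $R(R+1)\cdots(R+d-1)/d!$.
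\end{proof}

The second lemma handles the orientable side. Its last hypothesis is the Giambelli compatibility of~\cite{BOS06}.

\begin{lemma}\label{lem:giambelli}
Let $\E:\F(t)[\pi_1,\pi_2,\dots]\to\F((t))$ be $\F(t)$-linear, with a kernel satisfying \textup{(L)}. Suppose that for each partition $\mu$, with Frobenius coordinates $(\alpha|\beta)$, there is a polynomial $S_\mu$ whose top part is the Schur function $s_\mu$ in the power sums $\pi_k$, and that
\[
\E S_\mu=\det\bigl(\E S_{(\alpha_i|\beta_j)}\bigr).
\]
Then the image of $\E$ generates a finitely generated $\F(t)$-algebra.
\end{lemma}

\begin{proof}
By the Pieri rule, the $s_\mu$ with $\mu$ not a hook span an ideal. At a zero of this ideal, the complete symmetric functions satisfy $h_ih_j=h_{i+1}h_{j-1}$ for $i\ge j\ge2$. So $(h_i)_{i\ge1}$ is geometric if $h_1\neq0$ and is zero otherwise. In both cases $\sum h_iz^i$ is rational. If also $\pi_k=0$ for $k>d$, this series is the exponential of a polynomial, so it equals $1$.

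By the Nullstellensatz, every homogeneous $f$ of large degree is then a combination of non-hook Schur functions modulo the ideal in (L). So $\E f$ is a polynomial in values of $\E$ on lower degrees.
\end{proof}

The determinantal hypothesis holds when $\E S_\mu=(s_\mu^\perp\tau_0)/\tau_0$ for a KP tau function $\tau_0$, evaluated at any point. Here $s_\mu^\perp=s_\mu(\partial_{p_1},2\partial_{p_2},\dots)$. This is a standard form of the Pl\"ucker relations~\cite{MJD00}.

\subsection{Rational weights}
We prove Theorem~\ref{thm:ode} in case (a). Write $G=G_1/G_2$, with $G_i$ of degree $d_i$ and leading coefficient $g_i$, and put $d=\max(d_1-2,d_2)$. A superscript $0$ denotes averages for $r=s=1$.

Let $\K$ be the field generated over $\F(t)$ by the \emph{orientable correlators}
\[
\av f^0_{G(\cdot+k)}\big/\av1^0_{G(\cdot+k)},\qquad k\in\Z,\quad f\in\F[\pi_1,\pi_2,\dots].
\]
Let $\N$ be the kernel of $\av\cdot_G$ on $\K[\pi_1,\pi_2,\dots]$. To compute top parts of series, we give degree $1$ to $x$ and to the $y_a$.

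\emph{Condition (L).} We have $Y_\la(x)=x-r\sum_k\pi_kx^{-k}$ up to terms of negative total degree. For homogeneous $f$ and $i\ge1$, the coefficient of $x^{-i}$ in~\eqref{eq:nek} gives an element of $\N$. Its top part is that of $r\,(tg_1\pi_{i+d_1-2}-g_2\pi_{i+d_2})f$, which is a nonzero multiple of $\pi_{i+d}f$. This proves (L), for every $(r,s)$.

\emph{A relation with the orientable model.} Apply Theorem~\ref{thm:main}(ii) with $\tilde r=\tilde s=1$, $\tilde G=G(\cdot+k)$ and $f=1$. We may take for $\tilde f$ a constant times $\prod_jG(x+j)^{n_j}$, where
\[
\sum_jn_jq^j=\frac{q^r\Delta(q)-q}{q-1}.
\]
This is a polynomial because $\Delta(1)=1$.

The poles of~\eqref{eq:wr} outside $\Z$ come only from $\tilde f$ and from the boxes of $\nu$ in $\phi_\pm$. They are cleared by $D(x)=\prod_{j\in I}G_1(x+j)G_2(x+j)$, for a finite multiset $I$ of integers depending only on $r$ and $s$. So $D$ times~\eqref{eq:wr} is a polynomial. Its second term is $O(x^{k_0-k-2})$, where $k_0$ depends only on $r,s,d_1,d_2$. Hence
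\begin{equation}\label{eq:relH}
[x^{-1}]\,D(x)\,(x)_k\,\phi_-(x)\,\tilde\phi_+(x-k)=0\qquad(k\ge k_0).
\end{equation}

\emph{Condition (B).} Apply~\eqref{eq:relH} to the weight
\[
G(c)\prod_{a=1}^d\frac{y_a-c+s}{y_a-c},
\]
and expand at $y_a=\infty$. This is legitimate because, after multiplication by $D$, every factor involving both $x$ and $y_a$ is a polynomial. Divide by $\av1^0_{G(\cdot+k-1)}$, so that the coefficients of $\tilde\phi_+$ lie in $\K$. Each coefficient in the $y_a$ then gives an element of $\N$.

We list the top parts of the factors, up to nonzero scalars and powers of $x$.
\begin{itemize}
\item The polynomial $D$ gives $\prod_a(1-y_a/x)^{2|I|}$.
\item The boxes of $\la$ give $\exp\sum_j\frac{\pi_j}j\bigl(rx^{-j}+\sum_ay_a^{-j}\bigr)$.
\item By Lemma~\ref{lem:rect}, the sum over $\nu$ gives the leading term of $\bigl(1-t\frac{g_1}{g_2}x^{d_1-d_2-2}\bigr)^{|\la_-|}$, which is a nonzero monomial in $x$.
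\item The factors $A_-$, $(x)_k$ and $\tilde\phi_+$ give powers of $x$.
\end{itemize}
The total power of $x$ is $k$ plus a constant. This is (B), with $z=1/x$, $\rho=r$, and $R$ depending only on $r,s,d_1,d_2$.

\emph{Conclusion.} By Lemma~\ref{lem:rank}, the series $(t\partial_t)^jZ=s^{-j}\av{\pi_1^j}_G$ span a $\K$-space of dimension at most $\binom{R+d-1}d$. This gives the linear equation.

For $r=s=1$, the series $\sum_\la t^{|\la|}s_\la(p)\frac{\dim\la}{|\la|!}\prod_{c\in\la}G(c+k)$ is a KP tau function~\cite{OS01,GJ08}. Applying $s_\mu^\perp$ at $p=(1,0,0,\dots)$ gives $\av{s^*_\mu}^0_{G(\cdot+k)}$. Here $s_\mu^*$ is the shifted Schur function, a polynomial in the $\pi_j$ with top part $s_\mu$~\cite{OO98}.

By Lemma~\ref{lem:giambelli}, for each $k$ the orientable correlators generate a field of finite transcendence degree over $\F(t)$. This field is stable under $t\partial_t$. So every element of $\K$ is differentially algebraic. By transitivity, $Z$ and $t\partial_t\log Z$ are differentially algebraic too.\qed

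\subsection{Maps and bipartite maps}
We prove Theorem~\ref{thm:ode} in case (b). Now $\pi_k=\sum_ix_i^k$, and we make the substitution~\eqref{eq:subs}. Write $w'/w=B/A$, where $A,B\in\F[t,x]$ and $A_0$ divides $A$. With degrees taken in $x$, put
\[
\delta=\deg B-\deg A,\qquad d=\deg B-1 .
\]
We have $\delta\ge0$, because the leading term of $w_0'/w_0$ cannot cancel against terms that contain $t$.

A superscript $0$ now denotes averages with the interaction $\prod(x_i-x_j)^2$ and the weight $w^s$. After rescaling $t$, the series $\av1^0_M$ is the orientable series with face weights $rp_k$. Let $\K$ be the field generated over $\F(t)$ by the orientable correlators $\av f^0_M/\av1^0_M$, with $M\in ru+\Z$. Let $\N$ be the kernel of $\av\cdot_u$ on $\K[\pi_1,\pi_2,\dots]$.

Each identity below is proved for large integers $N$ and large $\gamma$. It extends to all $u$ and $v$ by polynomiality.

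\emph{Condition (L).} Integrate by parts along the vector field $\sum_iA(x_i)x_i^k\partial_{x_i}$, with a homogeneous $f$ inserted. The result lies in $\N$. Its top part is a nonzero multiple of $\pi_{k+d+1}f$, because the terms that do not involve $B$ have degree at most $\deg f+k+\deg A-1$. The same proof applies to the orientable averages.

\emph{A relation with the orientable model.} The top part of $J_{\la_\pm}(\xi)$ comes from $\xi_1^{|\la_\pm|}$ alone, and it is a nonzero multiple of $x^{\delta|\la_\pm|}$. Since $\ell\ge|\la_\pm|$, multiplication by $A^\ell$ clears all denominators coming from $w'/w$. By Theorem~\ref{thm:maps}, $P=A^\ell\av{\Psi_+}_N$ is a polynomial, of degree
\[
n=rN+\ell\deg A+\delta|\la_+| .
\]
The series $A^\ell\av{\Psi_-}_{N+s}$ has degree $-r(N+s)+\ell\deg A+\delta|\la_-|$. So~\eqref{eq:cauchy} gives $\int x^jP\,w^s\,dx=0$ for $0\le j\le n-R$, where
\[
R=2\ell\deg A+\delta\bigl(|\la_+|+|\la_-|\bigr)-rs+2 .
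\]
By partial fractions, $[x^{-1}]\,P\av{\prod_i(x-x_i)^{-1}}^0_M$ is a multiple of $\int P\av{\prod_i(x-x_i)}^0_{M-1}w^s\,dx$. The last average is a polynomial of degree $M-1$. Hence
\begin{equation}\label{eq:relM}
[x^{-1}]\;A^\ell\,\av{\Psi_+}_N\,\Bigl\langle\prod_i(x-x_i)^{-1}\Bigr\rangle^0_{n-k+1}=0\qquad(k\ge R).
\end{equation}

\emph{Condition (B).} Apply~\eqref{eq:relM} to $w\prod_{a=1}^d(1-x/y_a)^{-1}$, a formal series in the $1/y_a$. This multiplies $A$ by $\prod_a(y_a-x)$, leaves $\delta$ unchanged, and increases $R$ by $2\ell d$. Divide by the orientable partition function taken at $y_a=\infty$. Up to a nonzero scalar, the top part of the relation is the coefficient of $x^{-k}$ in
\[
\prod_a(1-y_a/x)^\ell\,\exp\sum_j\frac{\pi_j}j\Bigl(-rx^{-j}+\sum_ay_a^{-j}\Bigr).
\]
This is (B) with $\rho=-r$.

\emph{Conclusion.} Let $f$ be homogeneous. Rescaling the $x_i$ by $t$ shows that $t\partial_t\av f$ equals
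\[
\av{(\theta\pi_2-\theta u(u+b)-\deg f)f}\qquad\text{or}\qquad\av{(\theta\pi_1-\theta uv-\deg f)f},
\]
for maps or bipartite maps respectively. So all the series $(t\partial_t)^j\tau$ are averages of polynomials, and Lemma~\ref{lem:rank} gives the linear equation.

The orientable series is a KP tau function in its face variables~\cite{GJ08}. Up to a factor that is a constant to the power $|\mu|$, the operator $s_\mu^\perp$ inserts $s_\mu(x_1,x_2,\dots)$. So Lemma~\ref{lem:giambelli} applies with $S_\mu=s_\mu$, and we conclude as in case (a).\qed

\appendix
\section{An equation for $b=2$}

For triangulations, $p_k=\delta_{k,3}$, $A=1$ and $\delta=2$. If $b$ is a nonnegative integer, then $r=1$ and $R=b+1$. Writing $\E$ for normalized averages, the first relation~\eqref{eq:relM} reads
\[
\sum_{i=0}^{b+1}(-1)^i\,\E_u[e_i]\ \E^0_{u-b}[h_{b+1-i}]=0 .
\]
Let $T$ be the series of rooted triangulations, $U=T+u(u+b)$ and $\vartheta=t\partial_t$. Integration by parts gives
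\[
\E\pi_2=U,\qquad\E\pi_3=t^{-3}T,\qquad\operatorname{Cov}(\pi_1,\pi_2)=(1+b)t^3(\vartheta+4)U .
\]
The cumulants of $\pi_1$ are $k_1=t^3U$ and $k_{j+1}=(1+b)\bigl(t^3(\vartheta+j)k_j+u\delta_{j,1}\bigr)$.

Take $b=2$. Let $\tilde T$ and $\tilde U$ be the orientable series at vertex weight $u-2$, and put $Y=\tilde U-U$ and $X=(\vartheta+4)(\tilde U+3U)$. The relation becomes
\begin{multline*}
2(T-\tilde T)=t^6\bigl(3Y^2+3X+(12u-6)Y-16u-4\bigr)\\
+t^{12}\bigl(Y^3+3XY+(\vartheta+8)(\vartheta+4)(\tilde U-9U)\bigr).
\end{multline*}
It determines $T$ from the orientable series, which at vertex weight $u$ begins with $(4u^3+u)t^6+(32u^4+28u^2)t^{12}$. One finds
\[
T=(4u^3+18u^2+23u)\,t^6+(32u^4+236u^3+668u^2+684u)\,t^{12}+\cdots .
\]
The coefficients $18=9b$ and $236=118b$ agree with the numbers of triangulations of the projective plane tabulated in~\cite{BCD22}.

\end{document}
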